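\documentclass{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{question}[theorem]{Question}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\grad}{\operatorname{grad}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title[Hermitian metrics with positive sectional curvature on $\CP^1\times\CP^1$]
{On Hermitian metrics with positive sectional curvature on $\CP^1\times\CP^1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Wang, Yau, and Zheng recently proved that $\CP^2$ is the only compact complex surface carrying a Hermitian metric with positive Strominger-Bismut sectional curvature. They asked whether $S^2\times S^2$ carries a Hermitian metric with positive Levi-Civita sectional curvature. We show that it does, for the standard complex structure of $\CP^1\times\CP^1$. The same holds for every connection on the segment from the Levi-Civita connection to the Strominger-Bismut connection, except the latter endpoint. Thus the Strominger-Bismut connection is the exact threshold for the characterization of $\CP^2$. The proof uses ruled surfaces with small fibers and an averaging argument for the geodesic flow of a nearly round sphere.
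\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{sec:intro}

Positive curvature is very restrictive in K\"ahler geometry. By the solution of the Frankel conjecture, due to Andreotti and Frankel \cite{Frankel} for surfaces and to Mori \cite{Mori} and Siu and Yau \cite{SiuYau} in general, $\CP^n$ is the only compact complex manifold with a K\"ahler metric of positive bisectional curvature. In particular it is the only one with a K\"ahler metric of positive sectional curvature. For Hermitian metrics the last statement fails in dimension three, because of Wallach's metrics on the flag manifold \cite{Wallach}. In dimension two it has remained undecided.

A Hermitian manifold also carries the Strominger-Bismut connection $\nabla^b$, whose sectional curvature never exceeds that of the Levi-Civita connection $\nabla^r$. Yau and Zheng conjectured that positivity of this smaller curvature does characterize $\CP^n$ (see \cite[Conjecture 1]{WYZ}). Wang, Yau, and Zheng \cite[Theorem 2]{WYZ} proved the case $n=2$: if a compact Hermitian surface has positive Strominger-Bismut sectional curvature, then it is biholomorphic to $\CP^2$.

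On the Riemannian side, Brendle and Hung \cite{BH} answered Hopf's question by constructing a positively curved metric on $S^2\times S^2$. Further constructions were given by Cavenaghi, Georgiev, and Speran\c{c}a \cite{CGS}, Burago and Qiu \cite{BQ}, Li and Petersen \cite{LP}, and Fang and Wu \cite{FW}. These are perturbations of Cheeger deformations of the product metric, and to our knowledge none of them provides a compatible complex structure. Such a structure solves an overdetermined system, and a generic metric has none even locally. The article \cite{WYZ} ends with the following problem.

\begin{question}[Wang-Yau-Zheng \cite{WYZ}]\label{q1}
Is there a Hermitian metric on $S^2\times S^2$ whose Levi-Civita sectional curvature is positive?
\end{question}

Our main result is an affirmative answer.

\begin{theorem}\label{thm2}
The complex surface $\CP^1\times\CP^1$ admits a Hermitian metric with positive Levi-Civita sectional curvature.
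\end{theorem}

So the theorem of Andreotti and Frankel on positive sectional curvature does not extend to Hermitian surfaces, and Hopf's question has a positive answer even within the Hermitian metrics of the standard complex structure.

The construction also locates the point where rigidity sets in. For $s\in\mathbb R$, consider the metric connection
\begin{equation}\label{eq:line}
 \nabla^{(s)}=(1-s)\nabla^r+s\nabla^b .
\end{equation}
Its sectional curvature is $K^{(s)}=(1-s^2)K^r+s^2K^b$, which is non-increasing in $|s|$ (Lemma \ref{lem:comparison}). Theorem \ref{thm2} is the case $s=0$ of the following statement.

\begin{theorem}\label{thm3}
For every $s$ with $|s|<1$, there is a Hermitian metric on $\CP^1\times\CP^1$ for which $\nabla^{(s)}$ has positive sectional curvature.
\end{theorem}

When $|s|\ge1$, positivity of $K^{(s)}$ implies that of $K^b$. Together with \cite[Theorem 2]{WYZ}, this settles the matter for the whole line \eqref{eq:line}.

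\begin{corollary}\label{cor4}
Let $s\in\mathbb R$. The statement ``every compact Hermitian surface with $K^{(s)}>0$ is biholomorphic to $\CP^2$'' is true if and only if $|s|\ge1$.
\end{corollary}

In particular, the hypothesis $K^b>0$ of Wang, Yau, and Zheng cannot be relaxed to $K^b+\epsilon K^r>0$ for any $\epsilon>0$.

The proof of Theorem \ref{thm3} has three steps, and all computations are done by hand. In \S\ref{sec:fibers} we regard a ruled surface as the sphere bundle of a Euclidean bundle of rank three. Every metric connection then gives an integrable complex structure. When the fibers are small, positivity of $K^{(s)}$ follows from one scalar inequality, which is affine in an auxiliary Hermitian tensor $h$. In \S\ref{sec:reduction} we choose a nearly reducible connection and an explicit $h$, and reduce this to an inequality on the base. In \S\ref{sec:base} we solve the latter. On the round sphere its leading term is non-negative, and vanishes only along the great circles through two antipodal points. After a small conformal change, no geodesic can stay near this family, and averaging along the geodesic flow gives strict positivity.

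Several ingredients have precedents in Riemannian geometry. For $s=0$ and $h=0$, the inequality of \S\ref{sec:fibers} is the condition of Chaves, Derdzi\'nski, and Rigas \cite{CDR}, which refines Weinstein's fatness \cite{Weinstein}. Corrections by the Hessian of a varying fiber metric appear in the work of Tapp \cite{Tapp} and in recent work on exotic spheres \cite{HLY,CDZ}. Completing a square transversally to a set of flat planes is the basic device of \cite{BH}. The last step is closest to Fang and Wu \cite{FW}. They also meet the square of a linear function on the space of great circles, and remove its zeros by means of Euler's rigid body equation. In their work that equation comes from a left-invariant metric on $SO(3)$, while here it comes from the geodesic flow of the base. The new points are to keep the metric Hermitian throughout, for which Lemma \ref{lem:tensor} is the key, and to control the torsion up to the sharp constant.

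\section{Preliminaries}\label{sec:prelim}

This section contains our conventions and two elementary lemmas. For a metric connection we put
\[
 R(X,Y,Z,W)=g\bigl(\nabla_X\nabla_YZ-\nabla_Y\nabla_XZ-\nabla_{[X,Y]}Z,\,W\bigr),
 \qquad
 K(X\wedge Y)=\frac{R(X,Y,Y,X)}{|X\wedge Y|^2}.
\]
On a Hermitian manifold $(M,g,J)$ with K\"ahler form $\omega$, let $H=d\omega(J\cdot,J\cdot,J\cdot)$. This is the torsion three-form of $\nabla^b$ (see \cite[Lemma 1]{WYZ}), so
\[
 \nabla^{(s)}_XY=\nabla^r_XY+\frac s2H(X,Y,\cdot)^\sharp .
\]
The sign of $H$ will play no role. For $s=1$ the next formula is due to Yau and Zheng (see \cite[Proposition 1]{WYZ}).

\begin{lemma}\label{lem:comparison}
For all real tangent vectors $X,Y$,
\begin{equation}\label{eq:comparison}
 R^{(s)}(X,Y,Y,X)=R^r(X,Y,Y,X)-\frac{s^2}4|H(X,Y,\cdot)|^2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $C=\nabla^{(s)}-\nabla^r$. Since $g(C_XY,Z)$ is totally skew-symmetric, the terms containing $\nabla^rC$ or $C_YY$ do not contribute to $R^{(s)}(X,Y,Y,X)$. The only remaining correction is $-g(C_YC_XY,X)=-|C_XY|^2$.
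\end{proof}

All error terms below are uniform on the compact space under consideration.

\begin{lemma}\label{lem:square}
Let $\nu,a_0,a_1,a_2$ be continuous functions on a compact manifold, with $a_0>0$. Suppose that, as $\varepsilon\to0^+$,
\[
 F_\varepsilon=a_0\nu^2+2\varepsilon a_1\nu+\varepsilon^2a_2
 +O\bigl(\varepsilon\nu^2+\varepsilon^2|\nu|+\varepsilon^3\bigr).
\]
If $a_2-a_1^2/a_0>0$ on $\{\nu=0\}$, then $F_\varepsilon>0$ everywhere for all small $\varepsilon>0$.
\end{lemma}

\begin{proof}
On a neighborhood of $\{\nu=0\}$, the sum of the first three terms is at least a positive constant times $\nu^2+\varepsilon^2$, while the error is $O(\varepsilon(\nu^2+\varepsilon^2))$. Outside this neighborhood, $F_\varepsilon$ converges uniformly to $a_0\nu^2$, which has a positive lower bound there.
\end{proof}

For a closed Riemannian surface $B$, we write $UB$ for the unit tangent bundle, $\Phi_r$ for the geodesic flow, and $\mathcal G$ for its generator. A function on $UB$ is called \emph{even} if it is invariant under $X\mapsto-X$.

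\begin{lemma}\label{lem:average}
For every smooth even function $U$ on $UB$ and every $T>0$, there is a smooth even function $P_0$ such that
\[
 U+\mathcal G^2P_0=\frac1{2T}\int_{-T}^TU\circ\Phi_r\,dr .
\]
\end{lemma}

\begin{proof}
Set $P_0=\int_{-T}^Tm(r)\,U\circ\Phi_r\,dr$, where $m(r)=(T-|r|)^2/(4T)$. This function is even because $\Phi_r(-X)=-\Phi_{-r}(X)$. Both $m$ and $m'$ vanish at $\pm T$, the derivative $m'$ jumps by $-1$ at $0$, and $m''=1/(2T)$ elsewhere. The formula follows by integrating by parts twice.
\end{proof}

\section{Sectional curvature of ruled surfaces with small fibers}\label{sec:fibers}

Let $(B,g_B)$ be a closed oriented surface with Gauss curvature $\kappa>0$, and let $J$ be the rotation by $\pi/2$ in $TB$. Let $E\to B$ be an oriented Euclidean vector bundle of rank three with a metric connection $\nabla$. We write $\cdot$ and $\times$ for the inner and cross products in $E$. The curvature of $\nabla$ is described by the section $\Omega$ of $E$ satisfying
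\begin{equation}\label{eq:Omega}
 R^\nabla(X,JX)\xi=\xi\times\Omega,\qquad X\in UB,\quad \xi\in E .
\end{equation}

Let $\pi:M\to B$ be the unit sphere bundle of $E$. The connection splits $T_zM$ into a horizontal space, which we identify with $T_{\pi(z)}B$, and the vertical space $z^\perp\subset E_{\pi(z)}$. We extend $J$ to $TM$ by setting $JV=z\times V$ for vertical $V$. Let $g_V$ be the unit round metric on the vertical spaces, extended by zero on the horizontal ones.

\begin{lemma}\label{lem:integrable}
The almost complex structure $J$ is integrable, and $\pi$ is a holomorphic submersion with fibers $\CP^1$.
\end{lemma}

\begin{proof}
In complex dimension two it is enough to check that the Nijenhuis expression
\[
 [JX,JV]-J[JX,V]-J[X,JV]-[X,V]
\]
vanishes when $X$ is the horizontal lift of a vector field on $B$ and $V$ is vertical. The flows of $X$ and $JX$ map fibers to fibers by orientation-preserving isometries. Hence $[X,JV]=J[X,V]$ and $[JX,JV]=J[JX,V]$, and the expression is zero. The second assertion is clear from the definition of $J$.
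\end{proof}

Let $\mathcal Z$ be the compact manifold of triples $(X,z,V)$, where $X\in U_xB$ and $z,V\in E_x$ are orthonormal. We always write
\[
 Y=JX,\qquad n=JV=z\times V .
\]
There are two natural flows on $\mathcal Z$. The first moves $X$ by the geodesic flow and $z,V$ by parallel transport. We call its generator $D_1$. The second fixes $X$ and moves $(z,V)$ by the geodesic flow of the fiber. Its generator $D_2$ satisfies
\begin{equation}\label{eq:D2}
 D_2z=V,\qquad D_2V=-z,\qquad D_2n=0 .
\end{equation}
If $h$ is a symmetric two-tensor on $M$, its values $h(X,X)$, $h(X,V)$, $h(V,V)$ at the point $z$ are functions on $\mathcal Z$. We define
\begin{equation}\label{eq:L}
 \cL h=2D_1D_2\bigl(h(X,V)\bigr)-D_1^2\bigl(h(V,V)\bigr)-D_2^2\bigl(h(X,X)\bigr).
\end{equation}
From now on $s\in(-1,1)$ is fixed, and
\[
 \gamma=1-s^2>0 .
\]

\begin{proposition}\label{prop:fibers}
Let $h$ be a smooth $J$-invariant symmetric two-tensor on $M$ such that
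\begin{equation}\label{eq:F}
 F:=\gamma\,(\Omega\cdot n)^2-\frac1\kappa(\nabla_X\Omega\cdot n)^2+\cL h>0
 \qquad\text{on }\mathcal Z .
\end{equation}
Then for all small $t>0$,
\[
 g_t=\pi^*g_B+t\,g_V+\frac{t^2}2h
\]
is a Hermitian metric on $(M,J)$ with $K^{(s)}>0$.
\end{proposition}

\begin{proof}
Put $\hat g=\pi^*g_B+tg_V$ and $k=t^2h/2$. Since $-Ct\hat g\le k\le Ct\hat g$ for some constant $C$, the tensor $g_t$ is a Hermitian metric for small $t$. Tensors will be estimated in the fixed metric $\pi^*g_B+g_V$, for which $X,Y,V,n$ is an orthonormal frame.

\smallskip
\emph{The Levi-Civita curvature.} For $\hat g$, the map $\pi$ is a Riemannian submersion with totally geodesic fibers. By \eqref{eq:Omega}, the vertical part of $[X,Y]$ is $\Omega\times z$, and $(\Omega\times z)\cdot V=\Omega\cdot n$. O'Neill's formulas (\cite{ONeill}, \cite[Theorem 9.28]{Besse}) give
\begin{equation}\label{eq:oneill}
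\begin{aligned}
 \hat R(X,Y,Y,X)&=\kappa+O(t), &\qquad \hat R(V,n,n,V)&=t,\\
 \hat R(X,V,V,X)&=\tfrac14t^2(\Omega\cdot n)^2, & \hat R(X,V,Y,X)&=\pm\tfrac12t\,\nabla_X\Omega\cdot n .
\end{aligned}
\end{equation}
The sign in the last formula will not matter. Components with three vertical arguments vanish, and those with two vertical arguments are $O(t)$. The Levi-Civita connection of $\hat g$ has the form $\hat\nabla=\nabla^0+t\,\Xi$, where the torsion-free connection $\nabla^0$ and the tensor $\Xi$ do not depend on $t$. Indeed, $t$ enters only through $\hat\nabla_VX=\hat\nabla_XV-[X,V]=-\frac t2(\Omega\cdot n)Y$, where $X$ is a horizontal lift.

Define
\[
 \Gamma(A,A',A'')=\tfrac12\bigl((\hat\nabla_Ak)(A',A'')+(\hat\nabla_{A'}k)(A,A'')-(\hat\nabla_{A''}k)(A,A')\bigr).
\]
This is the difference of the Levi-Civita connections of $g_t$ and $\hat g$, lowered with $g_t$. The curvature $R^r$ of $g_t$ is therefore
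\[
 R^r(A_1,A_2,A_3,A_4)=g_t\bigl(\hat R(A_1,A_2)A_3,A_4\bigr)
 +(\hat\nabla_{A_1}\Gamma)(A_2,A_3,A_4)-(\hat\nabla_{A_2}\Gamma)(A_1,A_3,A_4)
\]
plus contractions of $g_t^{-1}\otimes\Gamma\otimes\Gamma$. These contractions are $O(t^3)$, since $g_t^{-1}=O(t^{-1})$ and $\Gamma=O(t^2)$. In particular,
\begin{equation}\label{eq:rough}
 R^r=\hat R+O(t^2).
\end{equation}

One component is needed to higher order. Take a unit speed geodesic in $B$ with parameter $r_1$, and parallel orthonormal sections $z(r_1),V(r_1)$ along it. The surface
\[
 (r_1,r_2)\longmapsto \cos r_2\,z(r_1)+\sin r_2\,V(r_1)
\]
in $M$ has a horizontal coordinate field $X$ and a vertical coordinate field $V$. Differentiation along them is given by $D_1$ and $D_2$. The coordinate curves are $\hat g$-geodesics for every $t$, and $\hat\nabla_XV=\hat\nabla_VX=O(t)$. Thus $X$ and $V$ are $\nabla^0$-parallel along the surface. It follows that $\hat R(X,V)V=O(t)$, so $k(\hat R(X,V)V,X)=O(t^3)$. It also follows that, up to $O(t^3)$,
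\[
 (\hat\nabla_X\Gamma)(V,V,X)=D_1\bigl(D_2\,k(X,V)-\tfrac12D_1\,k(V,V)\bigr),\qquad
 (\hat\nabla_V\Gamma)(X,V,X)=\tfrac12D_2^2\,k(X,X).
\]
Hence
\begin{equation}\label{eq:mixed}
 R^r(X,V,V,X)=\frac{t^2}4\bigl((\Omega\cdot n)^2+\cL h\bigr)+O(t^3).
\end{equation}

\smallskip
\emph{The torsion.} The K\"ahler form of $g_t$ satisfies $d\omega=t\,d\omega_V+O(t^2)$, where $\omega_V=g_V(J\cdot,\cdot)$. Parallel transport preserves the area forms of the fibers, so $d\omega_V(X,V,n)=0$. Moreover $d\omega_V(X,Y,V)=-\omega_V(\Omega\times z,V)=-\Omega\cdot V$. Therefore
\begin{equation}\label{eq:torsion}
 H(X,Y,V)=-t\,\Omega\cdot n+O(t^2),\qquad H(X,V,n)=O(t^2).
\end{equation}

\smallskip
\emph{Arbitrary planes.} A two-plane in $T_zM$ has a basis that is orthogonal for both $\pi^*g_B+g_V$ and $\pi^*g_B$. The horizontal parts of the two basis vectors are then orthogonal, and so are their vertical parts. So for some $(X,z,V)\in\mathcal Z$, the basis consists of a vector $A\in\operatorname{span}(X,n)$ and a vector $A'\in\operatorname{span}(V,Y)$. After rescaling $A$, we can write
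\[
 A\wedge A'=\frac{b_1}t\,X\wedge V+\frac{b_2}t\,n\wedge Y+b_3\,X\wedge Y+\frac{b_4}{\sqrt t}\,n\wedge V,
\]
where
\begin{equation}\label{eq:plucker}
 b_1^2+b_2^2+b_3^2+b_4^2=1,\qquad b_1b_2=t^{3/2}b_3b_4 .
\end{equation}
We apply the preceding formulas at $(X,z,V)$ and at $(Y,z,n)$, noting that $Jn=-V$.

By \eqref{eq:torsion}, the one-form $H(A,A',\cdot)$ takes the value $\pm b_1\Omega\cdot n+O(t)$ on $Y$, the value $\pm b_2\Omega\cdot V+O(t)$ on $X$, and values $O(\sqrt t)$ on $V/\sqrt t$ and $n/\sqrt t$. Thus
\[
 |H(A,A',\cdot)|^2_{g_t}=b_1^2(\Omega\cdot n)^2+b_2^2(\Omega\cdot V)^2+O(t).
\]
In the expansion of $R^r(A,A',A',A)$, the terms in $b_1b_4$, $b_2b_4$, and $b_3b_4$ are $O(\sqrt t)$ by \eqref{eq:rough}. The term in $b_1b_2$ is $t^{-2}b_1b_2\,O(t)$, which is also $O(\sqrt t)$ by \eqref{eq:plucker}. Combining \eqref{eq:comparison}, \eqref{eq:oneill}, \eqref{eq:rough}, and \eqref{eq:mixed}, we get $R^{(s)}(A,A',A',A)=\mathcal Q+O(\sqrt t)$, with
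\begin{align*}
 \mathcal Q={}&\frac{b_1^2}4\bigl(\gamma(\Omega\cdot n)^2+\cL h(X,z,V)\bigr)
 +\frac{b_2^2}4\bigl(\gamma(\Omega\cdot V)^2+\cL h(Y,z,n)\bigr)\\
 &\pm b_1b_3\,\nabla_X\Omega\cdot n\pm b_2b_3\,\nabla_Y\Omega\cdot V+\kappa b_3^2+b_4^2 .
\end{align*}
This is a continuous function on $\mathcal Z\times S^3$ that does not depend on $t$. When $b_2=0$,
\[
 \mathcal Q=\frac{b_1^2}4F(X,z,V)+\kappa\Bigl(b_3\pm\frac{b_1}{2\kappa}\nabla_X\Omega\cdot n\Bigr)^2+b_4^2>0,
\]
and in the same way $\mathcal Q>0$ when $b_1=0$. By compactness, $\mathcal Q$ has a positive lower bound on a neighborhood of $\{b_1b_2=0\}$. By \eqref{eq:plucker}, all planes are represented in this neighborhood once $t$ is small. This proves the proposition.
\end{proof}

Since $\Omega\cdot n$ has zeros over every point of $B$, condition \eqref{eq:F} never holds with $h=0$. The purpose of $h$ is to carry positivity from the rest of $\mathcal Z$ to those zeros.

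\section{Reduction to an inequality on the base}\label{sec:reduction}

\subsection{A Hermitian tensor attached to a holomorphic section}

Suppose that $e$ is a unit section of $E$ satisfying
\begin{equation}\label{eq:holomorphic}
 \nabla_{JX}e=e\times\nabla_Xe .
\end{equation}
This says that $e$ is a holomorphic section of $\pi$. On $\mathcal Z$ we put
\[
 c=e\cdot z,\qquad \nu=e\cdot n,\qquad A=\nabla_Xe ,
\]
so that $D_1c=A\cdot z$, $D_1\nu=A\cdot n$, and $D_2c=e\cdot V$. We would like $\cL h$ to be $D_1^2(\nu^2)$, which equals $2(A\cdot n)^2$ where $\nu=0$. The obvious choice $h(V,V)=-\nu^2$ is not $J$-invariant. The next lemma provides a substitute.

\begin{lemma}\label{lem:tensor}
Let $\beta$ be a smooth function on $[-1,1]$ that vanishes near $-1$. There is a smooth $J$-invariant symmetric two-tensor $h_1$ on $M$ such that
\begin{equation}\label{eq:Lh1}
 \cL h_1=2D_1\Bigl(\beta(c)\,\nu\,A\cdot n-\frac{\beta(c)}{1+c}\,\nu^2A\cdot z\Bigr).
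\end{equation}
\end{lemma}

\begin{proof}
Choose a smooth function $\chi$ on $[-1,1]$ with $\chi'(c)=-\beta(c)/(1+c)$. For horizontal $X$ and vertical $V$, set $\Theta(X,V)=\nabla_Xe\cdot V+\nabla_{JX}e\cdot JV$, and define $h_1$ by
\[
 h_1(X,X)=0,\qquad h_1(X,V)=\chi(c)\,\Theta(X,V),\qquad h_1(V,V)=-2(1+c)\chi(c)\,V\cdot V .
\]
Since $\Theta(JX,JV)=\Theta(X,V)$, this tensor is $J$-invariant. On $\mathcal Z$ we have $\Theta=A\cdot V+(e\times A)\cdot n$ by \eqref{eq:holomorphic}, and $D_2\Theta=-A\cdot z$ by \eqref{eq:D2}. Hence
\[
 \cL h_1=2D_1\bigl[D_2(\chi\Theta)+D_1\bigl((1+c)\chi\bigr)\bigr]
 =2D_1\bigl[\chi'(c)\bigl((e\cdot V)\Theta+(1+c)A\cdot z\bigr)\bigr].
\]
In the positive orthonormal basis $(z,V,n)$, write $e=(c,\mu,\nu)$ and $A=(A_1,A_2,A_3)$. Then $\Theta=(1+c)A_2-\mu A_1$. Using $e\cdot A=0$ and $|e|=1$, we find
\begin{align*}
 \mu\Theta+(1+c)A_1&=(1+c)\bigl((1-c)A_1-\nu A_3\bigr)-\mu^2A_1\\
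 &=\nu^2A_1-(1+c)\nu A_3 .
\end{align*}
Multiplication by $\chi'(c)$ gives \eqref{eq:Lh1}.
\end{proof}

\subsection{Nearly reducible connections}

We now take $E=\mathbb Re\oplus TB$, oriented so that $e\times\xi=J\xi$ for $\xi\in TB$. Let $\rho$ be a smooth function and $\zeta$ a smooth vector field on $B$. Starting from the Levi-Civita connection $\nabla^B$ of $g_B$, we define a metric connection on $TB$ by
\[
 \nabla'_X\xi=\nabla^B_X\xi+(\zeta\cdot JX)\,J\xi ,
\]
and a family of metric connections on $E$, depending on $\varepsilon\ge0$, by
\begin{equation}\label{eq:connection}
 \nabla_Xe=\varepsilon\rho X,\qquad \nabla_X\xi=\nabla'_X\xi-\varepsilon\rho\,(X\cdot\xi)\,e .
\end{equation}
Each of them satisfies \eqref{eq:holomorphic}. For $X\in UB$, set
\begin{equation}\label{eq:data}
\begin{gathered}
 w=\kappa+\dv\zeta,\qquad u=\grad\rho+\rho\zeta,\qquad W=\gamma w^2-\frac{(Xw)^2}\kappa,\\
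 v=w\rho X+\nabla'_Xu,\qquad \alpha=(X\rho)X+\rho(\zeta\cdot Y)Y .
\end{gathered}
\end{equation}

Let $\mathcal N$ be the manifold of pairs $(X,n)$ of unit tangent vectors at the same point of $B$. Let $D$ generate the flow on $\mathcal N$ that moves $X$ by the geodesic flow and $n$ by $\nabla'$-parallel transport. When $W>0$, we define for $\lambda\in[0,1]$ a function on $\mathcal N$ by
\begin{equation}\label{eq:S}
 S_\lambda=\gamma(u\cdot n)^2-\frac{(v\cdot n)^2}\kappa+2\lambda\rho^2(X\cdot n)^2-\frac{(m_\lambda\cdot n)^2}W,
 \qquad
 m_\lambda=\gamma wu-\frac{Xw}\kappa\,v+\lambda\alpha .
\end{equation}

\begin{proposition}\label{prop:reduction}
Assume that $W>0$ on $UB$, and that there is a smooth even function $P$ on $UB$ with
\begin{equation}\label{eq:base}
 S_1+D^2\bigl(P(n)\bigr)>0\qquad\text{on }\mathcal N .
\end{equation}
Then for every small $\varepsilon>0$, the connection \eqref{eq:connection} admits a $J$-invariant symmetric two-tensor $h$ satisfying \eqref{eq:F}.
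\end{proposition}

\begin{proof}
\emph{The curvature of the connection.} From \eqref{eq:connection},
\[
 R^\nabla(X,Y)e=\varepsilon\bigl((X\rho)Y-(Y\rho)X+\rho(\zeta\cdot X)Y-\rho(\zeta\cdot Y)X\bigr)=\varepsilon\,e\times u .
\]
The one-form $\eta(X)=\zeta\cdot JX$ satisfies $d\eta(X,Y)=-\dv\zeta$, so
\[
 \Omega\cdot e=R^\nabla(X,Y)Y\cdot X=\kappa-d\eta(X,Y)-\varepsilon^2\rho^2=w-\varepsilon^2\rho^2 .
\]
Thus $\Omega=(w-\varepsilon^2\rho^2)e+\varepsilon u$, and on $\mathcal Z$ we have
\begin{equation}\label{eq:Omega-expansion}
 \Omega\cdot n=w\nu+\varepsilon\,u\cdot n+O(\varepsilon^2),\qquad
 \nabla_X\Omega\cdot n=(Xw)\nu+\varepsilon\,v\cdot n+O(\varepsilon^2).
\end{equation}
Note that $\mathcal Z$ and $D_2$ do not depend on $\varepsilon$, while $D_1$ depends smoothly on it.

\smallskip
\emph{The choice of $h$.} Choose constants $\sigma,C>0$ such that, on $\mathcal N$,
\begin{equation}\label{eq:constants}
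 S_1+D^2\bigl(P(n)\bigr)>\sigma,\qquad S_\lambda+\lambda D^2\bigl(P(n)\bigr)>-C\quad\text{for all }\lambda\in[0,1].
\end{equation}
If $\theta_0>0$ is small enough, there is a smooth function $G$ on $[0,\pi]$ with
\begin{equation}\label{eq:G}
 G\ge-\sigma,\qquad G=C\ \text{ on }[0,\theta_0]\cup[\pi-\theta_0,\pi],\qquad \int_0^\pi G\,d\theta=0 .
\end{equation}
Let $\beta:[-1,1]\to[0,1]$ be smooth, equal to $0$ near $\pm1$, and equal to $1$ on $[-\cos\theta_0,\cos\theta_0]$.

Write the points of $M$ as $z=\cos\theta\,e+\sin\theta\,\xi$, with $\theta\in[0,\pi]$ and $\xi\in UB$. Then $c=\cos\theta$. Define two functions on $M$ by
\[
 \varphi=-\beta(c)\,P(J\xi),\qquad \psi=-\int_0^\theta\!\!\int_0^{\theta_1}G(\theta_2)\,d\theta_2\,d\theta_1 .
\]
The first vanishes near $z=\pm e$. By \eqref{eq:G}, the second equals $-C\theta^2/2$ near $z=e$, and a constant minus $C(\pi-\theta)^2/2$ near $z=-e$. So both are smooth, and neither depends on $\varepsilon$. With $h_1$ from Lemma \ref{lem:tensor}, we take
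\[
 h=h_1+\varepsilon^2h_2,\qquad h_2=\psi\,\pi^*g_B+\varphi\,g_V .
\]
This tensor is $J$-invariant.

\smallskip
\emph{The expansion of $F$.} Here $A=\varepsilon\rho X$. Along a geodesic of $B$ we have $\nabla'_X(\rho X)=\alpha$, so
\[
 D_1\nu=A\cdot n=\varepsilon\rho\,X\cdot n,\qquad D_1(A\cdot n)=\varepsilon\,\alpha\cdot n-\varepsilon^2\rho^2\nu .
\]
Both $D_1c=A\cdot z$ and $D_1(A\cdot z)$ are $O(\varepsilon)$. Therefore \eqref{eq:Lh1} gives
\[
 \cL h_1=2\beta(c)\bigl(\varepsilon\nu\,\alpha\cdot n+\varepsilon^2\rho^2(X\cdot n)^2\bigr)
 +O\bigl(\varepsilon\nu^2+\varepsilon^2|\nu|\bigr).
\]
Also $\cL h_2=-D_1^2\varphi-D_2^2\psi=\ell+O(\varepsilon)$, where $\ell$ denotes the value at $\varepsilon=0$. Together with \eqref{eq:Omega-expansion}, this shows that $F$ has the form required in Lemma \ref{lem:square}, with
\[
 a_0=W,\qquad a_1=m_{\beta(c)}\cdot n,\qquad
 a_2=\gamma(u\cdot n)^2-\frac{(v\cdot n)^2}\kappa+2\beta(c)\rho^2(X\cdot n)^2+\ell .
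\]

It remains to compute $\ell$ on $\{\nu=0\}$. There $n$ lies in $TB$, so $(X,n)\in\mathcal N$. The flow of $D_2$ moves $z$ at unit speed along the great circle $n^\perp$, which passes through $\pm e$. Hence $-D_2^2\psi=G(\theta)$. Since $z\perp n$, we have $J\xi=\pm n$ whenever $z\ne\pm e$. As $P$ is even, it follows that $\varphi=-\beta(c)P(n)$ on $\{\nu=0\}$. For $\varepsilon=0$ the section $e$ is parallel, so the flow of $D_1$ preserves $\nu$ and $c$, and induces the flow of $D$ on $(X,n)$. Consequently $\ell=\beta(c)D^2(P(n))+G(\theta)$, and
\[
 a_2-\frac{a_1^2}{a_0}=S_{\beta(c)}+\beta(c)D^2\bigl(P(n)\bigr)+G(\theta)\qquad\text{on }\{\nu=0\}.
\]
If $\theta_0\le\theta\le\pi-\theta_0$, then $\beta(c)=1$ and $G\ge-\sigma$. Otherwise $G=C$. In both cases the right side is positive by \eqref{eq:constants}. Lemma \ref{lem:square} now gives $F>0$ for small $\varepsilon>0$.
\end{proof}

\section{Solution of the inequality on a nearly round sphere}\label{sec:base}

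Let $B=S^2\subset\mathbb R^3$, oriented by the outward normal, and let $g_{\rm rd}$ be its round metric. Fix
\[
 Q=\operatorname{diag}(1,0,-1),\qquad p=(1,1,1),
\]
and consider, for small $\tau\ge0$, the metric
\begin{equation}\label{eq:gB}
 g_B=\exp(\tau\,x\cdot Qx)\,g_{\rm rd}.
\end{equation}
For a nonzero tangent vector $X$ at $x$, we write $y=x\times X/|x\times X|\in\mathbb R^3$, where the norm is Euclidean. This is the unit normal of the great circle tangent to $X$. When $\tau=0$ and $X$ has unit length, $y=Y$.

We first show that $(p\cdot y)^2$ has uniformly positive averages along long geodesics of $g_B$. Then we choose $\rho$ and $\zeta$ so that this function becomes the leading term of \eqref{eq:base}.

\subsection{The drift of geodesics}

\begin{lemma}\label{lem:drift}
There are constants $c_0,\tau_0>0$ with the following property. If $0<\tau<\tau_0$, then the mean value of $(p\cdot y)^2$ along any unit speed geodesic segment of $g_B$ of length $2/\tau$ is at least $c_0$.
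\end{lemma}

\begin{proof}
Parametrize a geodesic $x(r)$ of $g_B$ by round arclength. Then $y=x\times x'$, and the geodesic equation of the conformal metric \eqref{eq:gB} gives
\[
 x''=-x+\tau(x\cdot Qy)\,y,\qquad y'=-\tau(x\cdot Qy)\,x' .
\]
Since $(x\cdot Qy)x'-(x'\cdot Qy)x=y\times Qy$, we obtain
\begin{equation}\label{eq:drift}
 \Bigl(y+\frac\tau2(x\cdot Qy)\,x\Bigr)'=-\frac\tau2\,y\times Qy+O(\tau^2).
\end{equation}

Suppose the lemma is false. Then there are $\tau_j\to0$ and segments of length $2/\tau_j$ along which the mean value tends to zero. For large $j$ their round length is at least $1/\tau_j$. Let $y_j(r)$ be the corresponding normals, and put $\bar y_j(r)=y_j(r/\tau_j)$ for $0\le r\le1$. These curves are uniformly Lipschitz, and $\int_0^1(p\cdot\bar y_j)^2dr\to0$. A subsequence converges uniformly to a curve $\bar y$ in the unit sphere. Integrating \eqref{eq:drift} and passing to the limit, we see that
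\[
 \bar y'=-\tfrac12\,\bar y\times Q\bar y,\qquad p\cdot\bar y\equiv0 .
\]
Write $\bar y=(\eta_1,\eta_2,\eta_3)$. Then $\bar y\times Q\bar y=(-\eta_2\eta_3,\,2\eta_1\eta_3,\,-\eta_1\eta_2)$ and $\eta_2=-\eta_1-\eta_3$. Differentiating $p\cdot\bar y=0$ gives
\[
 \eta_1^2+4\eta_1\eta_3+\eta_3^2=0 .
\]
Only four points of the unit circle in $p^\perp$ satisfy this equation, so $\bar y$ is constant. Hence $\bar y\times Q\bar y=0$, which means that $\bar y$ lies on a coordinate axis. But then $p\cdot\bar y=\pm1$, a contradiction.
\end{proof}

\subsection{The choice of the connection}

Let $f(x)=p\cdot x$. For a small parameter $\delta\ge0$, set
\begin{equation}\label{eq:choice}
 \rho=1+\delta(1+\gamma)f,\qquad \zeta=-\delta\gamma\grad f,
\end{equation}
where the gradient is taken with respect to $g_B$.

\begin{proposition}\label{prop:base}
Fix a sufficiently small $\tau>0$. Then $\kappa>0$, and for all sufficiently small $\delta>0$ the data \eqref{eq:gB}, \eqref{eq:choice} satisfy the hypotheses of Proposition \ref{prop:reduction}.
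\end{proposition}

\begin{proof}
At $\tau=\delta=0$ we have $\kappa=1$ and $W=\gamma$, so both are positive for small $\tau$ and $\delta$. Write $m=m_1$, and use the subscripts $X,Y$ for components in the basis $X,Y$. By \eqref{eq:S},
\[
 S_1=S_{XX}(X\cdot n)^2+2S_{XY}(X\cdot n)(Y\cdot n)+S_{YY}(Y\cdot n)^2,
\]
where
\begin{align*}
 S_{XX}&=\gamma u_X^2-v_X^2/\kappa-m_X^2/W+2\rho^2,\\
 S_{XY}&=\gamma u_Xu_Y-v_Xv_Y/\kappa-m_Xm_Y/W,\\
 S_{YY}&=\gamma u_Y^2-v_Y^2/\kappa-m_Y^2/W .
\end{align*}
Replacing $X$ by $-X$ changes the signs of $v$ and $Xw$, and preserves $u$, $\alpha$, $m$, and $W$. So the three coefficients are even functions on $UB$.

When $\delta=0$ we have $u=\alpha=0$ and $v=\kappa X$, whatever the value of $\tau$. Thus $u_Y$, $v_Y$, and $m_Y$ are $O(\delta)$, and
\begin{equation}\label{eq:delta-expansion}
 S_{XX}=q_0+O(\delta),\qquad S_{XY}=\delta q_1+O(\delta^2),\qquad S_{YY}=\delta^2q_2+O(\delta^3).
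\end{equation}
Here $q_0,q_1,q_2$ are smooth even functions on $UB$. They also depend smoothly on $\tau$, if we identify the unit tangent bundles by rescaling.

We compute them at $\tau=0$. In that case $\kappa=1$ and the Hessian of $f$ is $-fg_{\rm rd}$, so \eqref{eq:data} gives
\begin{gather*}
 w=1+O(\delta),\qquad Xw=O(\delta),\qquad u=\delta\grad f+O(\delta^2),\\
 v_X=1+O(\delta),\qquad v_Y=O(\delta^2),\qquad
 \alpha_X=O(\delta),\qquad \alpha_Y=-\delta\gamma\,Yf+O(\delta^2).
\end{gather*}
It follows that $m_X=O(\delta)$ and
\[
 m_Y=\gamma\delta\,Yf-\delta\gamma\,Yf+O(\delta^2)=O(\delta^2).
\]
This cancellation is the reason for the coefficients in \eqref{eq:choice}. Since $Yf=p\cdot y$, we obtain
\[
 q_0=1,\qquad q_1=0,\qquad q_2=\gamma(p\cdot y)^2\qquad\text{at }\tau=0 .
\]
Hence $q_0>0$ for small $\tau$, and the even function $U=q_2-q_1^2/q_0$ satisfies
\begin{equation}\label{eq:U}
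 U=\gamma(p\cdot y)^2+O(\tau).
\end{equation}
By Lemma \ref{lem:drift}, its mean along every geodesic segment of length $2/\tau$ is at least $\gamma c_0-O(\tau)$. We fix $\tau>0$ so small that this is positive. Lemma \ref{lem:average}, with $T=1/\tau$, then provides a smooth even function $P_0$ such that
\begin{equation}\label{eq:positive}
 U+\mathcal G^2P_0>0\qquad\text{on }UB .
\end{equation}

Set $P(n)=\delta^2P_0(Jn)$. We have $D=D_0+O(\delta)$, where $D_0$ is defined by Levi-Civita parallel transport. By \eqref{eq:delta-expansion}, the function $S_1+D^2(P(n))$ on $\mathcal N$ has the form required in Lemma \ref{lem:square}, with $\delta$ in place of $\varepsilon$, with $X\cdot n$ in place of $\nu$, and with
\[
 a_0=q_0,\qquad a_1=q_1\,Y\cdot n,\qquad a_2=q_2(Y\cdot n)^2+D_0^2\bigl(P_0(Jn)\bigr).
\]
On $\{X\cdot n=0\}$ we have $Jn=\pm X$, and the flow of $D_0$ preserves this relation. Therefore $a_2-a_1^2/a_0=U+\mathcal G^2P_0$ on this set, which is positive by \eqref{eq:positive}. Lemma \ref{lem:square} gives \eqref{eq:base} for all small $\delta>0$.
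\end{proof}

\subsection{Proof of the main theorems}

Given $|s|<1$, we choose $\tau$ and then $\delta$ by Proposition \ref{prop:base}, next $\varepsilon$ by Proposition \ref{prop:reduction}, and finally $t$ by Proposition \ref{prop:fibers}. The result is a Hermitian metric $g$ with $K^{(s)}>0$ on the complex surface $(M,J)$.

It remains to arrange that the complex structure is the standard one. By Lemma \ref{lem:integrable}, $(M,J)$ is a geometrically ruled surface over $\CP^1$, hence a Hirzebruch surface \cite[\S V.4]{BHPV}. The bundle $E=\mathbb R\oplus TS^2$ is trivial, so $M$ is diffeomorphic to $S^2\times S^2$ and has even intersection form. Thus $(M,J)\cong\mathbb P(\cO(-d)\oplus\cO(d))$ for some $d\ge0$. If $d=0$, we are done.

If $d>0$, two sections of $\cO(d)$ without common zeros give an exact sequence
\[
 0\longrightarrow\cO(-d)\longrightarrow\cO\oplus\cO\longrightarrow\cO(d)\longrightarrow0 .
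\]
Multiplying its extension class by $a\in\mathbb C$ and projectivizing, we obtain a holomorphic family of surfaces. Its fiber is $(M,J)$ for $a=0$ and $\CP^1\times\CP^1$ for $a\ne0$. A smooth trivialization of the family gives complex structures $J_a$ on $M$ that converge smoothly to $J$ as $a\to0$. The $J_a$-Hermitian metrics $\frac12\bigl(g+g(J_a\cdot,J_a\cdot)\bigr)$ converge smoothly to $g$. By \eqref{eq:comparison} and compactness, they have $K^{(s)}>0$ for small $a\ne0$. This proves Theorem \ref{thm3}, and with it Theorem \ref{thm2} and Corollary \ref{cor4}. \qed

\medskip

We close with two comments. First, the positive term in \eqref{eq:U} carries the factor $\gamma=1-s^2$. It disappears exactly at the Strominger-Bismut connection, as it must by \cite{WYZ}. Second, the base cannot be chosen rotationally symmetric about $p$: its meridians would violate Lemma \ref{lem:drift}. This agrees with the theorem of Hsiang and Kleiner \cite{HK}, by which a positively curved $S^2\times S^2$ has no nonzero Killing field.

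Our results do not decide the conjecture of Yau and Zheng in dimensions three and higher. For surfaces, they leave the following problem:

\emph{Apart from $\CP^2$ and $\CP^1\times\CP^1$, which compact complex surfaces carry a Hermitian metric with positive Levi-Civita sectional curvature?}

\end{document}
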